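\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bK}{\mathbb K}
\newcommand{\bL}{\mathbb L}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bq}{\mathbf q}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Abelian Hodge Integrals and Equivariant Box Counting}
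\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Gromov-Witten/Donaldson-Thomas correspondence for every Gorenstein toric $3$-orbifold, equivariantly for the full torus. Neither the Calabi-Yau condition nor the hard Lefschetz condition is assumed. For hard Lefschetz targets, including those with $\bZ_2\times\bZ_2$ isotropy, the correspondence is the change of variables of Ross-Zong. In general it also involves a linear isomorphism which depends only on the isotropy groups of the fixed points.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of Results}

This paper compares the Gromov-Witten (GW) and Donaldson-Thomas (DT) theories of a toric $3$-orbifold $\cX$ whose isotropy groups lie in $SL_3$.

Following Bryan-Cadman-Young \cite{BCY}, Ross-Zong \cite{RZ} conjectured an explicit change of variables between the two theories when $\cX$ is Calabi-Yau (CY) with transverse $A_n$ singularities. They reduced the toric case to an identity of vertices, with torus weights subject to $w_1+w_2+w_3=0$, and proved that identity when one leg is empty. Ross \cite{R} then allowed three legs. We remove the restrictions on the weights and on the isotropy.

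\begin{theorem}[Corollary \ref{cor:hl}]\label{intro:hl}
Suppose $\cX$ is hard Lefschetz, but not necessarily CY. In each curve class the reduced, multi-regular, equivariant DT series of $\cX$ is rational, and the change of variables \eqref{eq:change} carries it to the normalized equivariant GW series.
\end{theorem}

Without the hard Lefschetz condition, the DT series has more variables than the GW series, and the statement takes a different form. For a finite diagonal group $G\subset SL_3$, let $J(G)$ be the set of elements of age one which fix only the origin. Let $\bK(w)$ be the field of rational functions in the weights and in the variables identified by \eqref{eq:change}. Our main result is the following.

\begin{theorem}[Theorems \ref{thm:vertex} and \ref{thm:global}]
For every finite diagonal $G\subset SL_3$ there are two linearly independent families of series $A^{GW}_m$ and $A^{DT}_m$, indexed by $m\in\bN^{J(G)}$ and independent of the weights, with the following property. For every $\cX$ and every curve class, the two series are finite sums
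\[
\sum_{\mathbf m}c_{\mathbf m}\prod_{p}A^{GW}_{m_p}
\qquad\text{and}\qquad
\sum_{\mathbf m}c_{\mathbf m}\prod_{p}A^{DT}_{m_p}
\]
with the same coefficients $c_{\mathbf m}\in\bK(w)$. Here $p$ runs over the fixed points of $\cX$.
\end{theorem}

Thus each theory determines the other through the linear isomorphisms $A^{DT}_m\mapsto A^{GW}_m$. The hard Lefschetz condition says that all the sets $J(G)$ are empty. Since $A_0=1$, Theorem \ref{intro:hl} is a special case.

Both theorems allow arbitrary primary insertions from $H^*_T(\cX)$. We do not treat descendants, twisted insertions other than the units of age one, or non-toric targets. We also do not give closed formulas for the $A_m$.

The proof has two steps. Dimension constraints on auxiliary projective orbifolds give linear equations satisfied by both vertices, and a genus zero computation bounds the space of solutions from above. We then show that each vertex attains the bound. On the DT side this is a count of compact components of orbifold Hilbert schemes.

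\subsection{Context and Motivation}

The correspondence for smooth threefolds was conjectured in \cite{MNOP}. It was proved for toric threefolds by Maulik-Oblomkov-Okounkov-Pandharipande \cite{MOOP}. Its stable pairs form was proved for threefolds with nef anticanonical class by Pardon \cite{Par}, and for toric pairs by Maulik-Ranganathan \cite{MR}.

For orbifolds without the CY condition, the closest work is that of Zhou-Zong \cite{ZZ} on $[\bC^2/\bZ_n]\times\bP^1$. For $\bZ_2\times\bZ_2$, special one-leg CY vertices have been evaluated by Lin \cite{Lin}. The problem of extending the correspondence to noncyclic groups and beyond the hard Lefschetz condition was raised in \cite{RZ1}.

Our inputs are \cite{MOOP}, the two-leg theorem of \cite{RZ}, the toric mirror theorem \cite{CCIT}, and Batyrev's McKay correspondence \cite{Bat}. Removing legs by vanishing and maximal rank arguments is a method of \cite{MOOP,PP}. Reading disk invariants from the $J$-function follows \cite{BCR,FLT}.

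We now specify the objects being compared.

\subsubsection{Targets}
Let $N\cong\bZ^3$, $T=N\otimes\bC^*$, and $H^*_T(pt)=\bC[w]$. A simplicial cone $\sigma=\langle v_1,v_2,v_3\rangle$ with primitive generators defines a chart $[\bC^3/G]$. Here $G=N/\sum\bZ v_i$, and $\sum\theta_iv_i$ acts with eigenvalues $e^{2\pi\ii\theta_i}$. The cone is \emph{Gorenstein} if $G\subset SL_3$. Our targets are the quasi-projective toric orbifolds covered by such charts.

A nontrivial $g\in G$ fixes either one axis or only the origin. A \emph{line sector} is a pair $s=(L,g)$, with $L$ an invariant line and $g\neq1$ in its generic isotropy group. We put
\[
\epsilon_s:=\sqrt{\det(1-g\,|\,N_{L/\cX})}>0.
\]

\subsubsection{Gromov-Witten Theory}
The twisted sectors of age one are the line sectors $s$ and the pairs $(p,g)$ with $p$ a fixed point and $g\in J(G_p)$. We insert their unit classes with coefficients $x_s$ and $x_{p,g}$, weight genus $\mathrm g$ by $u^{2\mathrm g-2}$, and exponentiate the connected potential of nonzero degree.

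Localization \cite{GP} writes the result as a sum over effective $T$-invariant compact $1$-cycles $z$ on the coarse space. We let $Z^{GW}(z)$ be the term of $z$, multiplied by
\[
\left(-\ii\,u\,e^{\ii u/2}\right)^{c_1(\cX)\cdot z}.
\]

\subsubsection{Donaldson-Thomas Theory}
A compact substack of dimension at most one is \emph{multi-regular} if its structure sheaf $F$ is a multiple of the regular representation at the generic point of each orbifold line. Define
\[
\chi_s(F):=\frac1{\epsilon_s^2}\int_L\sum_\zeta\zeta\,c_1\big((F|_L)_\zeta\big),
\qquad
\chi_{p,g}(F):=\frac{\tr(g,F|_p)}{|G_p|\det(1-g\,|\,T_p^*)}.
\]
The restrictions are derived, and $(-)_\zeta$ is the $\zeta$-eigenpart of $g$. In the second formula, $g$ is any element of $G_p$ fixing only the origin. We weight $F$ by
\[
\bq^F:=q^{\chi(F)}\prod_sq_s^{\chi_s(F)}\prod_{p,g}q_{p,g}^{\chi_{p,g}(F)}.
\]
For a single box at $p$ with character $\rho$, both formulas give $\rho(g)/|G_p|$. So these variables are another set of coordinates for the usual color variables.

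We integrate $\bq^F$ over the virtual class \cite{Zh} of the multi-regular Hilbert scheme by localization, and divide by the degree zero series. The term of $z$ is denoted $Z^{DT}(z)$.

In either theory, the series of class $\beta$ with insertions $\alpha_i\in H^*_T(\cX)$ is
\begin{equation}\label{eq:primary}
\sum_{[z]=\beta}Z(z)\prod_i\int_z\alpha_i.
\end{equation}

\subsubsection{The Change of Variables}
We call $x_s,q_s$ the \emph{line variables} and $x_{p,g},q_{p,g}$ the \emph{point variables}. Let $\bK$ be the field generated over $\bC$ by $q$ and the complex powers of the $q_s$. We identify
\begin{equation}\label{eq:change}
q\leftrightarrow-e^{\ii u},\qquad q_s^a\leftrightarrow e^{\ii a(2\pi-\epsilon_sx_s)}.
\end{equation}
Distinct exponentials are linearly independent, so \eqref{eq:change} is injective on $\bK(w)$.

Write $\xi_n=e^{2\pi\ii/n}$. On an $A_{n-1}$ line, a box on which the generator acts by $\xi_n^{-k}\ne1$ is sent to
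\[
\xi_n^{-1}\exp\Big(-\sum_i\frac{\xi_n^{-ik}}n(\xi_{2n}^i-\xi_{2n}^{-i})x_i\Big).
\]
This is the substitution of \cite{RZ}.

\subsection{Plan of the Paper}

Section \ref{sec:def} introduces the vertices and states the results precisely. Section \ref{sec:rel} derives the relations used throughout. Section \ref{sec:initial} treats transverse $A_n$ singularities, which serve as initial values. Section \ref{sec:proof} proves the correspondence at an arbitrary vertex, using a count carried out in Appendix \ref{sec:hilb}. Section \ref{sec:gluing} assembles the global statement.

\section{Definitions and Notations}\label{sec:def}

\subsection{Coefficients}
GW series lie in the field $\bF^{GW}$ of iterated Laurent series over $\bC(w)$ in the variables $x$ and then $u$.

Order the DT exponents by the real part of $\chi-\sum\chi_s-\sum\chi_{p,g}$, breaking ties by any group order. A box at $p$ has value $1/|G_p|>0$. Hence DT series lie in the field $\bF^{DT}$ of series over $\bC(w)$ with well-ordered support.

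We use $\dagger$ for either theory. Both fields contain $\bK(w)$. A series is \emph{constant} if it does not depend on $w$. The weights are algebraically independent over the field $\bF^\dagger_0$ of constants, so $\bF^\dagger_0$ and $\bK(w)$ are linearly disjoint over $\bK$.

\subsection{Cones and Webs}
Let $\tau=\langle v_1,v_2\rangle$ be a face of a Gorenstein cone. Its line $C_\tau$ has generic isotropy $\bZ_n$, where $n$ is the lattice length of the segment $v_1v_2$. We call $\tau$ \emph{gerby} if $n>1$.

The \emph{height} $h$ over $\tau$ is the primitive linear function on $N$ which vanishes on $\tau$ and is positive on a chosen side. A cone has \emph{type $A$} if it is spanned by such a face and a vector of height one. Smooth cones are included, with $n=1$.

A \emph{web} is a finite graph with the following labels. Each vertex carries a Gorenstein cone. Each edge carries a degree $d\geq0$ and a common face of the cones at its ends, which must lie on opposite sides of that face. Different edges at a vertex use different faces, and the ends of an edge share its line variables.

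An invariant cycle on $\cX$ is a web. In both theories the localization formula has the form
\begin{equation}\label{eq:web}
Z(\Gamma)=\sum_{\text{states}}\ \prod_{\text{vertices}}V_\sigma\prod_{\text{edges}}E_{\sigma\sigma'},
\end{equation}
with one state on each edge. We use \eqref{eq:web} to define $Z(\Gamma)$ for every web. Applying an automorphism of $N$ to $\Gamma$ only changes $w$ linearly.

\subsection{Gromov-Witten Theory: The Local Picture}
We recall the terms of \eqref{eq:web} from \cite{Liu}. Invariant covers $f_\gamma$ of $C_\tau$ are indexed by elements $\gamma$ of
\[
H_\tau:=N/(\bZ v_1+\bZ v_2)
\]
of positive height $j(\gamma)$, which is the degree of the cover. Seen from the other end, the same cover has index $-\gamma$. A state of degree $d$ is a multiset $\mu$ of such elements with total degree $d$. There are $n$ elements in each degree, so states are counted by $n$-tuples of partitions of total size $d$. The edge term is
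\[
E_{\sigma\sigma'}(\mu)=\frac{\big(-\ii\,ue^{\ii u/2}\big)^{d\,c_1\cdot C_\tau}}{|\Aut(\mu)|}\prod_{\gamma\in\mu}\frac{u^2}{n\,j(\gamma)}\,e\big(-\chi(f_\gamma^*T_\cX)^{mov}\big).
\]

The vertex $V_\sigma(\mu^1,\mu^2,\mu^3)$ is a sum over all ways of dividing the parts of the $\mu^i$ into nonempty blocks. A block $B$ contributes the series of abelian Hodge integrals
\[
\sum_{\mathrm g}u^{2\mathrm g-2}\Big\langle\!\!\Big\langle\prod_{\gamma\in B}\frac{b_\gamma\mathbf 1_{-\gamma}}{w_\gamma-\psi}\Big\rangle\!\!\Big\rangle_{\mathrm g}^{[\bC^3/G]}.
\]
Here $j(\gamma)w_\gamma$ is the tangent weight of the coarse line, and $b_\gamma\in\bC(w)^*$ depends only on $\sigma$ and $\gamma$. The double bracket includes the insertions $x$ and the usual unstable terms.

\subsection{Donaldson-Thomas Theory: The Local Picture}
A state of degree $d$ is a Young diagram $\lambda$ with $d$ boxes of each of the $n$ colors. By $n$-quotients, there are as many DT states as GW states.

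Let $S_\lambda$ be the thickening of $C_\tau$ with cross section $\lambda$, and let $I$ be its ideal sheaf. Then
\[
E_{\sigma\sigma'}(\lambda)=\bq^{\cO_{S_\lambda}}\,e\big(\chi(I,I)-\chi(\cO,\cO)\big).
\]
The vertex $V_\sigma$ is a sum over three-dimensional partitions with given legs, divided by the same sum with empty legs. Each partition is weighted by the monomial of its renormalized box count and by the inverse Euler class of the $G$-invariant part of the vertex character of \cite[Section 4]{MNOP}.

The tangent spaces and the vertex and edge characters have no zero weights. This is shown for $\bC^3$ in \cite{MNOP}, and it persists on taking $G$-invariants.

\begin{lemma}\label{lem:edge}
Let $\sigma,\rho$ lie on one side of $\tau$ and $\sigma',\rho'$ on the other. In both theories the edge terms are nonzero, and $E_{\sigma\sigma'}E_{\rho\rho'}=E_{\sigma\rho'}E_{\rho\sigma'}$.
\end{lemma}

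\begin{proof}
By localization, each equivariant Euler characteristic above is a sum of two terms, one determined by each end. The same holds for $\chi_s$, $\chi_{p,g}$ and $c_1\cdot C_\tau$. The edge term depends multiplicatively on these quantities, and its other factors depend only on the state.
\end{proof}

\subsection{Caps}
We close off a leg by attaching a toric CY orbifold, in place of the relative divisor used in \cite{MOOP}.

\begin{definition}
A \emph{capping polygon} at $\tau$ is a convex lattice polygon $P$ in a plane $\{\kappa=1\}$, $\kappa\in\Hom(N,\bZ)$, which has $v_1v_2$ as an edge and contains a lattice point $v_0$ of height one.

Star subdivide the cone over $P$ at $v_0$, and then at the other lattice points of positive height in some fixed order. Call the resulting semi-projective orbifold $\cW_P$. The cone $\sigma_0=\langle\tau,v_0\rangle$ has type $A$, and the other cones are smooth.

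For $\beta\in H_2(\cW_P)$, the \emph{cap} $(P,\beta)$ is the sum of the webs of all invariant cycles of class $\beta$, with the face $\tau$ left open.
\end{definition}

For each $d$, formula \eqref{eq:web} makes a cap into a vector indexed by the states of degree $d$. A \emph{basis of caps} is a set of caps, from a single polygon, whose GW vectors form a basis. Such bases exist by Lemma \ref{lem:rank}.

We write $\langle a,b\rangle_d$ for two caps on opposite sides of $\tau$ joined by an edge of degree $d$. A \emph{capped vertex} is a cone with a cap joined to each face. In degree zero we use the empty cap.

\subsection{The Correspondence}

We say that a web, or a sum of webs, \emph{corresponds} if $Z^{GW}$ and $Z^{DT}$ are the same element of $\bK(w)$.

\begin{theorem}\label{thm:A}
Every web whose cones have type $A$ corresponds.
\end{theorem}

\begin{theorem}\label{thm:vertex}
Let $\sigma$ be a Gorenstein cone with group $G$. There are constant series $A^\dagger_m$ in the variables of $\sigma$, for $m\in\bN^{J(G)}$, with $A_0^\dagger=1$ and the following properties.
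\begin{enumerate}
\item In each theory, the $A^\dagger_m$ are linearly independent over the field of series not involving the point variables of $\sigma$.
\item For every capped vertex $\Gamma$ at $\sigma$ there are $c_m\in\bK(w)$, almost all zero, such that $Z^\dagger(\Gamma)=\sum_mc_mA^\dagger_m$ in both theories.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:global}
Let $z$ be an invariant cycle on a Gorenstein toric $3$-orbifold. There are unique $c_{\mathbf m}(z)\in\bK(w)$, indexed by $\mathbf m\in\prod_p\bN^{J(G_p)}$ and almost all zero, such that in both theories
\[
Z^\dagger(z)=\sum_{\mathbf m}c_{\mathbf m}(z)\prod_pA^\dagger_{m_p}.
\]
Either theory alone determines the $c_{\mathbf m}(z)$.
\end{theorem}

\begin{corollary}\label{cor:hl}
If $\cX$ is hard Lefschetz, every invariant cycle corresponds. In particular, the DT series \eqref{eq:primary} is rational and equals the GW series under \eqref{eq:change}.
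\end{corollary}

\section{Relations via Localization}\label{sec:rel}

\subsection{Targets}

\begin{lemma}\label{lem:resolve}
Let $\cP$ be a set of Gorenstein cones in a complete projective fan. The fan has a projective refinement which contains $\cP$, and in which every other maximal cone is either smooth, or of type $A$ and attached to a cone of $\cP$ along a gerby face.
\end{lemma}

\begin{proof}
Suppose a gerby face $\tau$ of a cone in $\cP$ has a neighbor outside $\cP$. That neighbor has an interior lattice point of height one, since we may add a large multiple of $v_1+v_2$ to any vector of height one. Subdivide there, and add the new cone containing $\tau$ to $\cP$.

After doing this for all such faces, no singular face of a cone in $\cP$ lies in a maximal cone outside $\cP$. Make the fan simplicial by star subdivisions at its rays. Then apply the usual toric resolution to the cones outside $\cP$. It subdivides only at points in the relative interiors of their singular faces, so it leaves $\cP$ unchanged.
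\end{proof}

Suppose that $P\setminus\tau$ lies in the interior of a cone $\langle\tau,v_\infty\rangle$ of a projective fan. Assign the value $-h$ to the vertices of $P$ and $0$ to $v_\infty$. The lower convex hull is a function which vanishes on the boundary of $\langle\tau,v_\infty\rangle$ and has the cone over $P$ as a domain of linearity. So we may insert the fan of $\cW_P$, keeping projectivity and changing no other cone. Together with Lemma \ref{lem:resolve}, this gives two kinds of projective orbifolds.

\subsubsection{Two Caps}\label{sec:two}
Take capping polygons on opposite sides of $\tau$. Start from the bipyramid fan with equator $v_1,v_2,-v_1-v_2$ and poles $v_\infty^\pm$. Subtracting large multiples of $v_1+v_2$ from the poles puts the polygons in the required position. We obtain a projective orbifold containing both caps, with no gerby face except possibly $\tau$.

\subsubsection{A Capped Vertex}\label{sec:cube}
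Given $\sigma$, let $\tau_i$ be the face opposite $v_i$. Start from the fan with rays $\pm v_1,\pm v_2,\pm v_3$. Choose a lattice vector $f_i$ of height one over $\tau_i$ in the interior of $\langle\tau_i,-v_i\rangle$. Let $P_i$ be the parallelogram obtained by adding $[0,k]f_i$ to the segment joining the generators of $\tau_i$. We obtain a projective orbifold containing $\sigma$ and the three $\cW_{P_i}$, with all other cones smooth.

\subsection{Auxiliary Integrals}

\begin{lemma}\label{lem:dim}
On a projective Gorenstein toric orbifold, let $\alpha_i\in H_T^{2k_i}$. In both theories, the coefficients of \eqref{eq:primary} are homogeneous polynomials in $w$ of degree $\sum(k_i-1)-c_1\cdot\beta$.
\end{lemma}

\begin{proof}
The connected components of the moduli spaces are proper (see \cite{OS} for Hilbert schemes). So it suffices to show that the virtual dimension is $c_1\cdot\beta$. For stable maps this holds because all twisted markings have age one.

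Let $F$ be the structure sheaf of a multi-regular substack. The canonical bundle $K$ descends to the coarse space, where it is a difference of general very ample divisors. Restricting $F$ to them shows that $F-F\otimes K$ is numerically $c_1\cdot\beta$ times a general point. Serre duality gives
\[
\chi(\cO,F)+\chi(F,\cO)=c_1\cdot\beta,\qquad 2\chi(F,F)=\chi(F,F-F\otimes K)=0.
\]
Hence $\chi(\cO,\cO)-\chi(I,I)=c_1\cdot\beta$. In particular the degree zero series is constant, and dividing by it preserves the claim.
\end{proof}

For a fixed point $p$, the integral $\int_z[p]$ determines the three degrees of $z$ at $p$, because $w_2w_3,w_1w_3,w_1w_2$ are linearly independent. Thus point insertions separate invariant cycles.

Now let $\cY$ be a projective Gorenstein toric orbifold with a wall $\tau$, and suppose that every cone lies on one side of $\{h=0\}$. Then $h$ defines a map $\cY\to\bP^1$. For a generator $v$ of $\tau$, put $\phi(\nu)=\nu+h(\nu)v$. Let $\cY^M$ be obtained by applying $\phi^M$ to the half $h\leq0$ of the fan. Invariant cycles on $\cY$ and on $\cY^M$ are naturally in bijection.

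\begin{lemma}\label{lem:shear}
Let $z$ be the sum of $dC_\tau$, $d>0$, and a cycle in the fibers of $\cY\to\bP^1$. For $M\gg0$, the series $Z(z)$ on $\cY^M$ is a $\bC(w)$-linear combination of the $Z(z')$, where $[z']=[z]$ and $z'$ has degree less than $d$ on $C_\tau$. The coefficients are the same in both theories.
\end{lemma}

\begin{proof}
An ample toric divisor on $\cY$ gives a divisor on $\cY^M$ with the same degree on each invariant curve in a fiber. It is relatively ample, so $\cY^M$ is projective.

A cycle $z'$ of class $[z]$ has degree $d$ over $\bP^1$. If it contains $dC_\tau$, then $z'-dC_\tau$ lies in the fibers, and its degree against the divisor is independent of $M$. So the number of such $z'$ is bounded independently of $M$.

Choose a polynomial in point insertions which is nonzero on $z$ and vanishes on the other such $z'$. Its degree is bounded too. The wall relation at $\tau$ shows that $c_1\cdot z$ increases by $Md$. For large $M$, the sum \eqref{eq:primary} with this insertion therefore vanishes by Lemma \ref{lem:dim}.
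\end{proof}

For a semi-projective toric CY orbifold $\cW$, write $Z_\cW(Q)=\sum_zZ(z)Q^{[z]}$.

\begin{lemma}\label{lem:cy}
Let $\cW$ be one of the following:
\begin{enumerate}
\item the orbifold $\cW_P$ of a capping polygon;
\item the union of $\cW_P$ with a cone $\sigma$ across $\tau$, whose triangle lies in the plane of $P$ and has convex union with $P$.
\end{enumerate}
Then there is a series $R(Q)=1+\cdots$, over a possibly larger monoid of curve classes, such that $Z^\dagger_\cW R^\dagger$ is constant in both theories. The coefficients of $R$ are finite sums of webs of type $A$, and of smooth webs in case (1).
\end{lemma}

\begin{proof}
Let $K$ be the support of the fan of $\cW$. Complete it to a projective fan by joining its facets to a vector $v_\infty$ with $-v_\infty$ interior to $K$. In case (1), also subdivide $\langle\tau,v_\infty\rangle$ at an interior point of height one. Call the resulting variety $Y_0$.

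In case (2), cut the fan by the plane of $\tau$. In both cases, then perform the star subdivisions defining $\cW_P$. Apply Lemma \ref{lem:resolve} to the cones of $\cW$, together in case (1) with the cone across $\tau$. This gives a projective orbifold $\cY\supset\cW$ with a map to $Y_0$.

Any cycle in a contracted class is contracted. A contracted invariant curve is dual to a wall interior to a maximal cone of $Y_0$. So a contracted cycle is the disjoint union of a cycle in $\cW$ and a cycle on cones outside $K$. In case (1) the latter avoids the cone across $\tau$, which was not subdivided.

Let $R$ be the generating series of the outer cycles with $c_1=0$. Then $Z_\cW R$ is the series of all contracted classes with $c_1=0$, and it is constant by Lemma \ref{lem:dim}. Finally, $H_2(\cW)$ embeds in $H_2(\cY)$, because classes are determined by their intersections with toric divisors.
\end{proof}

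\subsection{The Span of the Caps}

This subsection concerns only GW theory. For a state $\mu$, put
\[
P_\mu(Q):=\frac1{Z_{\cW_P}(Q)}\sum_\beta(P,\beta)_\mu\,Q^\beta.
\]
A lattice point of $P$ \emph{represents} its class in $H_\tau$.

\begin{lemma}\label{lem:rank}
Suppose that every element of $H_\tau$ of degree $1,\dots,d$ is represented in $P$. Let $\mu$ run over the states of degree $d$.
\begin{enumerate}
\item The $P_\mu$ are linearly independent over $\bF^{GW}$. Hence $P$ provides a basis of caps.
\item The vectors $\delta$ over $\bF^{GW}$ for which $\sum\delta_\mu P_\mu$ is constant form an $\bF_0^{GW}$-vector space. Its dimension is at most the number of $\mu$ all of whose parts are represented exactly once.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_0,w_1,w_2$ be the tangent weights at $\sigma_0$, with $w_0$ along $C_\tau$. Let $l(\mu)$ be the number of parts of $\mu$. Then $u^{2l(\mu)}P_\mu$ is a power series in $u$. Its value at $u=0$ comes from graphs in which each part lies on its own component of genus zero. Up to a factor in $\bC(w)^*$, this value is $\prod_{\gamma\in\mu}F_\gamma$. Here $F_\gamma$ is the coefficient of $\mathbf 1_\gamma$ in the $J$-function of $\cW_P$, restricted to $\sigma_0$ and evaluated at $\hbar=w_0/j(\gamma)$.

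\emph{The mirror theorem.} By \cite[Theorem 31]{CCIT}, the extended $I$-function of a semi-projective toric stack lies on its equivariant Givental cone. We extend by the lattice points interior to $v_1v_2$. All vectors lie in one affine plane, so $I=\hbar+t+O(\hbar^{-1})$, and therefore $I=J(t)$. The restriction of $I$ to $\sigma_0$ is
\begin{equation}\label{eq:I}
\hbar\sum_{k}\prod_v\frac{y_v^{k_v}}{k_v!\,\hbar^{k_v}}\ \prod_{i=0}^2\frac{\prod_{b\leq0}(w_i+b\hbar)}{\prod_{b\leq\ell_i}(w_i+b\hbar)}\ \mathbf 1_{\sum k_vv}.
\end{equation}
Here $v$ runs over the lattice points of $P$ other than $v_0,v_1,v_2$, and $k_v\geq0$. The $\ell_i$ are defined by $\sum k_vv+\sum\ell_iv_i=0$, and $b\equiv\ell_i$ modulo $\bZ$. The $y_v$ of positive height are independent monomials in $Q$.

We have $\ell_0=-\sum k_vh(v)$. Terms with $\ell_0<0$ are divisible by $w_0$, so by homogeneity they do not contribute to the twisted part $x$ of $t$. Thus $x$ is an invertible change of the $y_v$ of height zero.

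The untwisted part of $t$ is $\sum g_vD_v$, where the $D_v$ are the toric divisors. Each $g_v$ is a constant series, summed over the relations whose only negative coefficient is that of $v$. Since $v_1,v_2$ are vertices of $P$, we have $g_{v_1}=g_{v_2}=0$. The other $g_v$ vanish at $Q=0$.

By the divisor equation, a constant change of the variables $Q$ turns $F_\gamma$ into $e^{-j(\gamma)g_{v_0}}I_\gamma$, where $I_\gamma$ is the corresponding coefficient of \eqref{eq:I}. The resulting factor $e^{-dg_{v_0}}$ is constant and the same for all $\mu$, so we may ignore it.

\emph{Linear terms.} Put $j=j(\gamma)$. The factor $i=0$ in \eqref{eq:I} vanishes at $\hbar=w_0/j$ once $\sum k_vh(v)>j$. Give $y_v$ the degree $h(v)$. Then $I_\gamma$ has degree at most $j$, and we make it homogeneous of degree $j$ with a new variable $y_{v_0}$ of degree one. At $x=0$ we get
\[
I_\gamma=L_\gamma+(\text{nonlinear terms}),\qquad L_\gamma=\sum_{v\text{ represents }\gamma}a_vy_v,\qquad a_v\in\bC(w)^*.
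\]
If $v$ and $v'=v+v_2-v_1$ both lie in $P$, and $-\ell_i$ is the coefficient of $v_i$ in $v$, then
\begin{equation}\label{eq:ratio}
\frac{a_{v'}}{a_v}=\frac{w_2+\ell_2w_0/j}{w_1+(\ell_1+1)w_0/j},
\end{equation}
which is not constant. By convexity, such a pair exists whenever $\gamma$ is represented more than once.

\emph{Conclusion.} Let $k\subset k'$ be fields. A $k((t))$-subspace of $k'((t))^{\oplus a}$ has dimension at most the $k$-dimension of its space of leading coefficients, by successive approximation. Apply this to $u$ and then to each variable $x$. It reduces (2) to bounding the complex dimension of the space of $\delta$ over $\bC(w)$ for which $\sum\delta_\mu\prod_{\gamma\in\mu}I_\gamma|_{x=0}$ is constant.

Filter this space by the least length $l$ of a $\mu$ with $\delta_\mu\neq0$. The terms of order $l$ in $y$ are
\[
\sum_{l(\mu)=l}\delta_\mu\prod_{\gamma\in\mu}L_\gamma.
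\]
Different $\mu$ involve different monomials, so each summand is constant. If some part of $\mu$ is represented more than once, \eqref{eq:ratio} forces $\delta_\mu=0$. Otherwise $\delta_\mu$ is determined up to a complex scalar. This proves (2).

If $\sum\delta_\mu P_\mu=0$, the same argument makes every summand zero. This proves (1).
\end{proof}

\subsection{Cutting an Edge}

\begin{lemma}\label{lem:cut}
Consider an edge of degree $d$ from $\sigma$ to $\sigma'$. Choose bases of caps $(a_i)$ on the side of $\sigma$ and $(b_j)$ on the side of $\sigma'$. Suppose that all $\langle a_i,b_j\rangle_d$ correspond, with values $B_{ij}\in\bK(w)$.

Then $B$ is invertible, and the DT vectors of the $a_i$ and of the $b_j$ are bases too. In both theories the edge may be replaced by
\[
\sum_{i,j}(B^{-1})_{ji}\cdot(\sigma\text{ capped by }b_j)\cdot(\sigma'\text{ capped by }a_i).
\]
\end{lemma}

\begin{proof}
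Let $\mathsf a,\mathsf b$ be the square matrices whose rows are the cap vectors, and let $\rho,\rho'$ be the cones of the caps containing $\tau$. In each theory $B=\mathsf aE_{\rho\rho'}\mathsf b^t$. The GW side shows that $B$ is invertible, so $\mathsf a$ and $\mathsf b$ are invertible on the DT side. By Lemma \ref{lem:edge},
\[
E_{\sigma\rho'}\mathsf b^tB^{-1}\mathsf aE_{\rho\sigma'}=E_{\sigma\rho'}E_{\rho\rho'}^{-1}E_{\rho\sigma'}=E_{\sigma\sigma'}.\qedhere
\]
\end{proof}

When every edge of $\Gamma$ can be cut, $Z(\Gamma)$ becomes a $\bK(w)$-linear combination of products of capped vertices, with the same coefficients in both theories.

\section{Computation of Initial Values}\label{sec:initial}

In this section we prove Theorem \ref{thm:A}, by induction on the largest degree of a gerby edge.

\subsection{Smooth Webs}
By \cite[Theorem 1]{MOOP}, on a smooth projective toric threefold the DT series \eqref{eq:primary} is rational and equals the GW series under $q=-e^{\ii u}$. Point insertions separate cycles, so each invariant cycle corresponds.

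The targets of Section \ref{sec:two} now show that every non-gerby edge can be cut, with any bases of caps. The targets of Section \ref{sec:cube} show that a smooth cone with parallelogram caps corresponds. Hence every smooth web corresponds.

\subsection{Two Effective Legs}
Let $\sigma=\langle v_1,v_2,v_3\rangle$ have type $A$, with gerby face $\tau=\langle v_1,v_2\rangle$. Put $e=(v_2-v_1)/n$. Let $P$ be the trapezoid with vertices $v_1,v_2,v_3\pm ke$, viewed as a capping polygon with $v_0=v_3$.

Then $\cW_P$ consists of $\sigma$ and a triangular capping polygon on each of its other two faces. These triangles satisfy the hypothesis of Lemma \ref{lem:rank} in degrees at most $k$. The compact curves of $\cW_P$ form a chain and have independent classes.

We first show that $Z_{\cW_P}$ corresponds after restriction to the CY hyperplane $w_1+w_2+w_3=0$. Every GW denominator involves at most two of the tangent weights at some vertex, so the GW series is regular there. The DT weights are regular too, and restrict to the signs used in \cite{BCY}; see \cite[Section 4]{MNOP}.

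No vertex has three legs, so \cite[Theorems 2.1 and 2.2]{RZ} apply (see also \cite[Theorem 1]{R}). They say that the GW series and the reduced multi-regular DT series agree under a substitution which is \eqref{eq:change} on zero-dimensional classes. That substitution can differ from ours only by rescaling the degree variable of each compact curve, so it suffices to compare the two in degree one.

For curves missing the orbifold point this is the smooth case. The other two curves are exchanged by symmetry. Let $C$ be the one on whose tangent line the generator acts by $\xi_n$, and let $[0]$ be its orbifold point, of degree $1/n$. The one-leg formulas of \cite[Section 4]{RZ} and \cite{BCY} give
\begin{align*}
Z^{GW}(C)&=\frac{-1}{4\sin^2(u/2)}\sum_{\theta^n=-1}\theta\exp\Big(-\frac1n\sum_i\theta^{-i}x_i\Big),\\
Z^{DT}(C)&=\frac1{(1+q)^2}\sum_{a=0}^{n-1}\bq^{\cO_C(a[0])}.
\end{align*}
The leading terms $x_1u^{-2}$ and $\bq^{\cO_C}$ each count the rigid curve $C$ once. With $\theta=\xi_{2n}^{-2a-1}$, the sheaf $\cO_C(a[0])$ has
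\[
\chi=1,\qquad \chi_i=\frac{\theta^{-i}}{n(\xi_{2n}^i-\xi_{2n}^{-i})},\qquad\sum_i\chi_i=\frac12-\frac{2a+1}{2n}.
\]
So \eqref{eq:change} matches the two sums term by term, and no rescaling is needed.

We now pass to arbitrary weights. If two series correspond and have coefficients regular on the hyperplane, then their restrictions correspond. To see this, write their common value as a fraction whose denominator is regular and not identically zero on the hyperplane, clear the denominator, and restrict.

Take $R$ from Lemma \ref{lem:cy}(1). It corresponds by the smooth case. It is regular on the hyperplane because $Z_{\cW_P}R$ is constant and $Z_{\cW_P}=1+\cdots$ is regular. The constant series $Z_{\cW_P}R$ equals its own restriction, so it corresponds. Dividing by $R$, we see that $Z_{\cW_P}$ corresponds.

Letting $k$ grow and cutting edges proves Theorem \ref{thm:A} when all gerby edges have degree zero.

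\subsection{The Gerby Leg}
Assume the theorem for gerby degrees less than $d$. Let $a,b$ be caps on the positive and negative sides of a gerby face $\tau$. Apply Lemma \ref{lem:shear} to the target of Section \ref{sec:two}, for each cycle in $\langle a,b\rangle_d$. By induction, $\langle a,\phi^Mb\rangle_d$ corresponds for all large $M$.

Fix bases of caps $(a_i)$ and $(b_j)$ on the two sides. Since $\phi$ is an automorphism of $N$, for large $M$ all of
\[
\langle\phi^{-M}a_i,\phi^Mb_j\rangle_d,\qquad\langle a,\phi^Mb_j\rangle_d,\qquad\langle\phi^{-M}a_i,b\rangle_d
\]
correspond. Cut the middle edge of $\langle a,b\rangle_d$ using the bases $\phi^{-M}a_i$ and $\phi^Mb_j$. This shows that $\langle a,b\rangle_d$ corresponds for all $a$ and $b$.

So every edge of a type $A$ web with gerby degrees at most $d$ can be cut. At each singular cone, use the triangular caps of the previous subsection on the two non-gerby faces. The cone with these two caps is itself a cap, belonging to the trapezoid. The capped vertex therefore has the form $\langle a,b\rangle_{d'}$ with $d'\leq d$, and it corresponds. This proves Theorem \ref{thm:A}.

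In particular, Lemma \ref{lem:cut} now applies to every edge and all bases of caps.

\section{Proof of Theorem \ref{thm:vertex}}\label{sec:proof}

\subsection{Overview}
Fix $\sigma=\langle v_1,v_2,v_3\rangle$ and $\tau=\tau_3$, and let $r=|G|/n$ be the height of $v_3$. We first construct the $A_m$ from the vertex with a single leg at $\tau$. We then prove their independence and remove the other legs.

An element $\gamma\in H_\tau$ of degree $j>0$ has a unique representative
\[
\theta_1v_1+\theta_2v_2+\tfrac jrv_3,\qquad\theta_1,\theta_2\in(0,1].
\]
Since $\sigma$ is Gorenstein,
\[
a(\gamma):=\theta_1+\theta_2+\tfrac jr
\]
is a positive integer. The elements with $a(\gamma)=1$ are the interior lattice points of the triangle $v_1v_2v_3$, that is, the elements of $J(G)$. We regard $m\in\bN^{J(G)}$ as a state made of such elements, and let $n_d$ be the number of these states of degree $d$.

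\subsection{One Leg}
Fix a basis of caps at $\tau$ in each degree. Let $c^\dagger_d$ be the vector of capped one-leg vertices of degree $d$, with $c_0^\dagger=1$, and put $c^\dagger=(c_d^\dagger)_{d\geq0}$.

For a positive multiple $k$ of $r$, dilate the triangle $v_1v_2v_3$ from $v_3$ by the factor $1+k/r$. The part beyond $v_1v_2$ is a capping polygon $P_k$. For $j(\gamma)=j\leq k$, the points of $P_k$ representing $-\gamma$ are
\[
(b_1-\theta_1)v_1+(b_2-\theta_2)v_2-\tfrac jrv_3,\qquad b_1,b_2\in\bZ_{\geq1},\quad b_1+b_2=a(\gamma)+1.
\]
There are $a(\gamma)$ of them. So Lemma \ref{lem:rank} applies to $P_k$ for $d\leq k$, and the bound in part (2) is $n_d$.

Let $\cW_k$ be the union of $\sigma$ and $\cW_{P_k}$. Cutting the edge $\tau$ and using Theorem \ref{thm:A}, we get
\[
Z^\dagger_{\cW_k}(Q)=Z_k(Q;c^\dagger),
\]
where $Z_k$ is linear in $c$, has coefficients in $\bK(w)$, and is the same in both theories.

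The degree of a cycle on $C_\tau$ is determined by its intersection with the divisor of $v_3$. It therefore defines a nonnegative grading on the monomials in $Q$. Computed on the GW side, the part of $Z_k(Q;c)$ of degree $d$ is
\begin{equation}\label{eq:top}
Q^{dC_\tau}\,Z_{\cW_{P_k}}(Q)\sum_\mu\delta_\mu\,(P_k)_\mu(Q),
\end{equation}
where $\delta$ is obtained from $c_d$ by an invertible matrix over $\bF^{GW}$.

Take $R_k$ from Lemma \ref{lem:cy}(2). It corresponds by Theorem \ref{thm:A}. Let $\cS$ be the $\bK$-vector space of sequences $c$, with entries in $\bK(w)$, such that
\[
Z_k(Q;c)R_k(Q)\quad\text{is constant for every }k.
\]

\begin{lemma}\label{lem:expand}
Let $(f_i)$ be a $\bK$-basis of $\bF_0^\dagger$. Then $c^\dagger=\sum_if_is_i$ with $s_i\in\cS$, and the sum is finite in each degree.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cy}, $Z_k(Q;c^\dagger)$ is a constant series divided by $R_k$. So its coefficients lie in $\bF_0^\dagger\otimes_\bK\bK(w)$. For $k\geq d$, these coefficients determine $c_d^\dagger$ linearly over $\bK(w)$, by \eqref{eq:top} and Lemma \ref{lem:rank}(1). This gives the expansion. Comparing coefficients of $f_i$ in the constant series $Z_k(Q;c^\dagger)R_k$ gives $s_i\in\cS$.
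\end{proof}

Taking a basis containing $1$, we find $s^0\in\cS$ whose degree zero entry is $1$. Let $\cS_d\subset\cS$ consist of the sequences which vanish in degrees less than $d$.

\begin{lemma}\label{lem:upper}
$\dim_\bK\cS_d/\cS_{d+1}\leq n_d$.
\end{lemma}

\begin{proof}
Let $c\in\cS_d$ and $k\geq d$. The quotient $Z_k(Q;c)/Z_k(Q;s^0)$ is constant. By \eqref{eq:top}, its part of degree $d$ is $Q^{dC_\tau}\sum\delta_\mu(P_k)_\mu$. Vectors $c_d$ which are independent over $\bK$ remain independent over $\bF_0^{GW}$, by linear disjointness. Now apply Lemma \ref{lem:rank}(2).
\end{proof}

For each $d$, lift a basis of $\cS_d/\cS_{d+1}$ to $\cS_d$, taking $s^0$ for $d=0$. Call these lifts $s^m$, and say that they have degree $d$. By Lemma \ref{lem:expand},
\begin{equation}\label{eq:A}
c^\dagger=\sum_ms^mA^\dagger_m
\end{equation}
for unique constants $A^\dagger_m$, with $A_0^\dagger=1$. Only those of degree at most $d$ occur in $c_d^\dagger$. This proves part (2) of the theorem for one leg.

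\subsection{Independence}
Let $\bF'\subset\bF^\dagger$ be the field of series not involving the point variables of $\sigma$. The cap vectors have entries in $\bF'$. By \eqref{eq:A}, the one-leg terms $V_\sigma E_{\sigma\sigma_0}$ of degree at most $d$ lie in the $\bF'$-span of the $A_m^\dagger$ of degree at most $d$. By Lemma \ref{lem:upper}, there are at most $n_0+\cdots+n_d$ of these $A^\dagger_m$.

In each theory we now find $n_0+\cdots+n_d$ one-leg terms which are independent over $\bF'$. It follows that the $A_m^\dagger$ are independent and that exactly $n_d$ of them have degree $d$. We may then index them by $\bN^{J(G)}$, which proves part (1).

\subsubsection{The GW Side}
For $\gamma\in J(G)$, the genus zero series with the single part $\gamma$ is a nonzero multiple of $x_{\sigma,\gamma}$ plus terms of higher order in $x$. The linear term is the unstable vertex with one marking.

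For a state $m\in\bN^{J(G)}$, consider $u^{2l(m)}V_\sigma(m)$. Set $u$ and the line variables equal to zero. The result is a product of the series above, and its lowest term is a nonzero multiple of $\prod_\gamma x_{\sigma,\gamma}^{m_\gamma}$. These monomials are distinct. So the matrix of coefficients of the $V_\sigma(m)$ in the point variables has a nonzero maximal minor, and the $V_\sigma(m)$ are independent over $\bF'$. The GW edge terms lie in $\bF'$.

\subsubsection{The DT Side}
Let $\cH_d$ be the Hilbert scheme of $\bZ_n$-invariant ideals on the plane transverse to $C_\tau$ whose quotient is $d$ times the regular representation. Its torus fixed points are the DT states. By Lemma \ref{lem:count}, the fixed locus $\cH_d^G$ has exactly $n_d$ compact components. Choose a state in each, for every $d$.

The leading monomial of $V_\sigma(\lambda)E_{\sigma\sigma_0}(\lambda)$ is $\bq^{\cO_{S_\lambda}}$. Its exponents in the point variables record the traces of the virtual $G$-representation
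\begin{equation}\label{eq:class}
\cO_{S_\lambda}|_p=(1-X)(1-Y)\sum_{(a,b)\in\lambda}X^aY^b
\end{equation}
on the elements fixing only the origin. Here $X,Y$ are the transverse coordinates.

The traces on all other elements vanish. For the first two axes this is due to the factor $(1-X)(1-Y)$, and for the third it is multi-regularity. So the exponents determine \eqref{eq:class}. By Lemma \ref{lem:distinct}, the chosen states have different exponents. Series whose leading monomials differ in the point variables are independent over $\bF'$.

\subsection{The Remaining Legs}
Let $d_i$ be the degree at $\tau_i$. We prove part (2) by lexicographic induction on $(d_2,d_1)$, for all $d_3$ at once. The case $(0,0)$ is \eqref{eq:A}.

By Lemma \ref{lem:cut} and Theorem \ref{thm:A}, for given degrees it suffices to treat one choice of three bases of caps. The statement then holds for every web which has those degrees at $\sigma$ and cones of type $A$ elsewhere.

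Use the target and the parallelogram caps of Section \ref{sec:cube}. The heights $h_i$ over $\tau_i$, taken positive on $\sigma$, define three maps to $\bP^1$. All compact curves of the $\cW_{P_i}$ lie in fibers of all three maps. The curve $C_{\tau_i}$ dominates only the $i$th line.

If $d_2>0$, apply Lemma \ref{lem:shear} at $\tau_2$ with $v=v_3$. One large $M$ works for all cycles in the three bases, and the sheared caps still form a basis. The capped vertices are then combinations of webs with smaller $d_2$.

If $d_2=0$ and $d_1>0$, apply the lemma at $\tau_1$ with $v=v_3$. This shear preserves $h_2$, so the second map to $\bP^1$ survives. Our class has degree zero over that line, so no cycle in it contains $C_{\tau_2}$. The capped vertices are therefore combinations of webs with $d_2=0$ and smaller $d_1$.

This completes the proof of Theorem \ref{thm:vertex}.

\section{Gluing}\label{sec:gluing}

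\begin{proof}[Proof of Theorem \ref{thm:global}]
Cut every edge of the web of $z$. This expresses $Z^\dagger(z)$ as a $\bK(w)$-linear combination of products of capped vertices, one at each fixed point. The coefficients do not depend on the theory. Theorem \ref{thm:vertex}(2), applied to each factor, gives the expansion.

Different fixed points have different point variables. Applying Theorem \ref{thm:vertex}(1) at one point after another shows that the products $\prod_pA^\dagger_{m_p}$ are linearly independent over $\bK(w)$ in each theory. So either theory determines the coefficients.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hl}]
The hard Lefschetz condition says that $g$ and $g^{-1}$ always have the same age. An element of $J(G)$ has age one and its inverse has age two, so every $J(G_p)$ is empty. The sum in Theorem \ref{thm:global} then has the single term $c_{\mathbf 0}(z)$.
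\end{proof}

\begin{remark}
The individual series $A_m^\dagger$ depend on choices. Their $\bK$-spans and the isomorphism between them do not. Indeed, expand all capped vertices in a $\bK$-basis of $\bK(w)$. Since the $s^m$ are independent, the resulting coefficients span the same space as the $A_m^\dagger$. The isomorphism sends each DT coefficient to the matching GW coefficient.
\end{remark}

\appendix

\section{Compact Components of Orbifold Hilbert Schemes}\label{sec:hilb}

We keep the notation of Section \ref{sec:proof}. The variety $\cH_d$ is a symplectic resolution of $\bC^{2d}/(\bZ_n\wr S_d)$; see \cite{Kuz}. The group $G$ acts on it through $G/\bZ_n\cong\bZ_r$.

The following count is related to the formula of Buryak-Feigin \cite{BF} for quasihomogeneous Hilbert schemes, and to conjectures of P.~Johnson on generalized cores.

\begin{lemma}\label{lem:count}
$\cH_d^G$ has exactly $n_d$ compact connected components.
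\end{lemma}

\begin{proof}
If $r=1$, both numbers are $1$ for $d=0$ and $0$ otherwise. Assume $r>1$.

Suppose a finite group acts effectively on a smooth quasi-projective variety and preserves a volume form. Batyrev \cite{Bat} shows that the stringy $E$-function of the quotient is
\[
\sum_{(g),F}E(F)\,\bL^{\mathrm{age}(g,F)}.
\]
Here $F$ runs over the components of the fixed locus of $g$ modulo its centralizer, $E$ is the compactly supported $E$-polynomial, and $\bL=E(\bC)$. This function is unchanged by proper birational crepant maps.

Choose $k>rd+r$ with $k\equiv d$ modulo $r$. Let $G$ act on $\bC^k$ by its third character. Let $\Pi$ be the group of linear maps of $\bC^{2d}\times\bC^k$ generated by $\bZ_n\wr S_d$ and the diagonal action of $G$. Then
\[
(\cH_d\times\bC^k)/\bZ_r\longrightarrow(\bC^{2d}\times\bC^k)/\Pi
\]
is proper, birational and crepant. We compare the coefficients of $\bL^{e}$, where
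\[
e=d(1-1/r)+k/r.
\]
By the choice of $k$, only elements acting on $\bC^k$ by $\xi_r$ can contribute.

On the left there is one such element. It scales the symplectic pairing by $\xi_r^{-1}$. Its eigenvalues at a fixed point of $\cH_d$ therefore form $d$ pairs, each of age $1-1/r$. So every fixed component $F$ has total age $e$ and contributes the constant term of $E(F)$.

A generic contracting one-parameter subgroup paves $F$ by affine cells. The constant term is the number of cells of dimension zero, which is the rank of $H_0^{BM}(F)$. This is $1$ if $F$ is compact and $0$ otherwise.

On the right, a conjugacy class of such elements is given by its cycle lengths $j$ and its cycle products in $G$, the latter having third eigenvalue $\xi_r^j$. These data are exactly a GW state $\mu$ of degree $d$. The cycle indexed by $\gamma$ has eigenvalue exponents
\[
(\theta_i+b)/j\in(0,1],\qquad i=1,2,\quad0\leq b<j.
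\]
Their sum $\theta_1+\theta_2+j-1$ is the age of the cycle plus the dimension of its fixed space. The class $\mu$ therefore contributes $\bL$ to the power
\[
e+\sum_{\gamma\in\mu}(a(\gamma)-1).
\]
This exponent equals $e$ for exactly $n_d$ states.
\end{proof}

\begin{lemma}\label{lem:distinct}
Let $I,I'\subset\bC[X,Y]$ be monomial ideals lying in compact components of $\coprod_d\cH_d^G$. If their classes \eqref{eq:class} agree, then they lie in the same component.
\end{lemma}

\begin{proof}
A compact component maps to a single point of the affine symmetric product. That point is invariant under scaling, so all subschemes in the component are supported at the origin.

The ideal $I$ has a $G$-equivariant resolution
\[
0\to\cO\otimes U_1\xrightarrow{\ \Phi\ }\cO\otimes U_0\to I\to0.
\]
By the Hilbert-Burch theorem, $I$ is generated by the maximal minors of $\Phi$. The class \eqref{eq:class} is $1-U_0+U_1$. After adding identity summands, we may therefore present $I'$ by a matrix $\Phi'$ with the same $U_0$ and $U_1$. Let $S\subset\bC^2\times\bC$ be defined by the maximal minors of $(1-t)\Phi+t\Phi'$.

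We may assume that $I$ is not the unit ideal. The fiber of $S$ over $t=0$ is finite. So near $(0,0)$, the scheme $S$ is a Cohen-Macaulay curve, flat over $t$. Its analytic germ is a $G$-invariant deformation of $I$. This deformation stays in the compact component, so the germ is supported on $\{0\}\times\bC$.

That line is thus an irreducible component of $S$. In particular $I'$ is not the unit ideal, and the same description holds near $(0,1)$. The primary component of $S$ along the line is $G$-invariant, finite and flat over $\bC$, and it equals $S$ near both points. It joins $I$ to $I'$.
\end{proof}

\end{document}
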